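\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{The optimal boundary regularity of $\infty$-harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k_*\approx9.440$ be the first Dirichlet eigenvalue of $-f''+\xi f'$ on $(0,1)$, and let $\alpha_*=1/(k_*-1)\approx0.118$. We show that $\alpha_*$, rather than Aronsson's exponent $1/3$, governs the Dirichlet problem for the $\infty$-Laplacian.
\begin{enumerate}
\item[(i)] In every dimension, solutions with $C^{1,1}$ data on $C^{1,1}$ domains satisfy a uniform $C^{1,\alpha}$ estimate at boundary points for all $\alpha<\alpha_*$. In the plane they belong to $C^{1,\alpha}(\overline\Omega)$.
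\item[(ii)] In every dimension $n\ge2$ this fails for all $\alpha>\alpha_*$, even where the boundary is flat and the data are linear. In particular, $C^{1,1/3}$ regularity does not hold up to the boundary.
\end{enumerate}
The main step is a Liouville theorem in a half-space, proved by a mountain pass argument on pairs of points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain. A continuous function is called $\infty$-harmonic when it satisfies $\Delta_\infty u=D^2uDu\cdot Du=0$ in the viscosity sense. The equation comes from Aronsson's work on Lipschitz extensions \cite{A67}. By Jensen \cite{J}, for continuous $g$ the problem
\begin{equation}\label{dir}
\Delta_\infty u=0\ \text{ in }\Omega,\qquad u=g\ \text{ on }\partial\Omega
\end{equation}
has exactly one solution $u\in C(\overline\Omega)$.

Aronsson's solution $|x_1|^{4/3}-|x_2|^{4/3}$ \cite{A84} led to the conjecture that the optimal regularity is $C^{1,1/3}$. See Dong--Peng--Zhang--Zhou \cite{DPZZ} for this conjecture and the related Liouville theorems. In the interior of planar domains, $C^1$ and $C^{1,\alpha}$ regularity are due to Savin \cite{S} and Evans--Savin \cite{ES}, Sobolev estimates were obtained in \cite{KZZ,DPZZ}, and Xu \cite{X} recently reached $C^{1,1/3}_{\rm loc}$. For $n\ge3$, Evans--Smart \cite{ESm} proved differentiability, and the preprint \cite{O} gives an interior $C^{1,\alpha}$ estimate with a non-explicit exponent.

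Less is known at the boundary. Wang--Yu \cite{WY} proved boundary differentiability for $C^1$ domains and data, and $u\in C^1(\overline\Omega)$ for planar $C^2$ domains and data. Under $C^1$ hypotheses the gradient may be discontinuous \cite{H}. Wang--Jiang \cite{WJ} record $C^{1,1/3}$ regularity up to the boundary as an open question, and obtain it under an extra condition on the level sets.

This paper determines the boundary exponent, which turns out not to be $1/3$. Let $k_*$ be the least $k$ for which
\begin{equation}\label{herm}
f''-\xi f'+kf=0
\end{equation}
has a nonzero solution with $f(0)=f(1)=0$, and put
\[
\alpha_*=\frac1{k_*-1}.
\]
Multiplying $f$ by $e^{-\xi^2/4}$ leads to the operator $-\partial_\xi^2+\xi^2/4-1/2$. Hence $\pi^2-\frac12<k_*<\pi^2-\frac14$ and $\frac19<\alpha_*<\frac18$. Numerically, $\alpha_*\approx0.1185$.

\begin{thm}\label{T1}
Let $n\ge2$, let $\Omega$ be a bounded $C^{1,1}$ domain, and let $0<\alpha<\alpha_*$. If $u$ solves \eqref{dir} with $g\in C^{1,1}(\R^n)$, then
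\begin{equation}\label{main}
|u(x)-u(x_0)-Du(x_0)\cdot(x-x_0)|\le C\|g\|_{C^{1,1}}|x-x_0|^{1+\alpha}
\end{equation}
for all $x_0\in\partial\Omega$ and $x\in\overline\Omega$, where $C=C(\alpha,\Omega)$.
\end{thm}

\begin{thm}\label{T2}
If in addition $n=2$, then $\|u\|_{C^{1,\alpha}(\overline\Omega)}\le C(\alpha,\Omega)\|g\|_{C^{1,1}}$.
\end{thm}

\begin{thm}\label{T3}
For each $n\ge2$ there are a smooth bounded convex domain $\Omega$ and a smooth $g$ with the following properties. Near $0\in\partial\Omega$ the boundary is flat and $g$ is linear. For every $\alpha>\alpha_*$ and every $C$, the estimate \eqref{main} fails in each neighborhood of $0$. In particular, $u\notin C^{1,\alpha}(\overline\Omega)$.
\end{thm}

The endpoint $\alpha=\alpha_*$ is not decided here. Nor is the interior conjecture for $n\ge3$; the lack of an explicit interior exponent is the reason why Theorem \ref{T2} is planar. Only Theorem \ref{T2} uses results of \cite{X}. The other theorems need no interior gradient regularity.

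The exponent $\alpha_*$ comes from points where $Du$ is nonzero and tangent to $\partial\Omega$. Blowing up near a nonzero gradient leads to the equation of Evans--Savin \cite{ES},
\begin{equation}\label{L}
\cL v:=v_{tt}+2Dv\cdot Dv_t+D^2vDv\cdot Dv=0,\qquad z=(t,x)\in\R^{1+n},
\end{equation}
where $D$ acts in $x$. Write $\|(t,x)\|_\alpha=|t|^{1/(1-\alpha)}+|x|$. We deduce Theorem \ref{T1} from the following Liouville theorem.

\begin{thm}\label{T4}
Let $0<\alpha<\alpha_*$ and let $\ell\ne0$ be a linear function on $\R^{1+n}$. Let $v\in C(\{\ell\ge0\})$ solve \eqref{L} in $\{\ell>0\}$ and vanish on $\{\ell=0\}$. Suppose that for each $z_0\in\{\ell=0\}$ there is $s=s(z_0)\in\R$ with
\begin{equation}\label{growth}
|v(z)-s\ell(z)|\le C_0\bigl(1+\|(t-t_0,\,x-x_0-(t-t_0)sD\ell)\|_\alpha\bigr)^{1+\alpha}
\end{equation}
in $\{\ell\ge0\}$, where $C_0$ is independent of $z_0$. Then $v$ is a multiple of $\ell$.
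\end{thm}

Its proof has three ingredients.
\begin{itemize}
\item Lemma \ref{V} builds planar barriers from solutions of \eqref{herm}. The underlying link with the heat equation is Aronsson's \cite{A68}; see also \cite{B}, and \cite{X} for its use across cusps.
\item Lemma \ref{bern} is a Bernstein estimate for tangential derivatives of nonnegative solutions. As in \cite{ESm,KZZ,DPZZ}, we work with exponentially harmonic approximations.
\item Lemma \ref{nopath} is the crucial point. In the plane one could use the fact that paths in $\{v>V\}$ and $\{v<V\}$ do not cross, in the spirit of \cite{S}. This gives nothing in higher dimensions. We replace it by a function of two points whose Hessian has \emph{two} positive directions at each critical point. Such a function has no mountain pass. The use of an index bound recalls the proof of the Lefschetz theorem in \cite{AF}.
\end{itemize}
The reduction of an estimate to a Liouville theorem for \eqref{L} on sheared boxes appears, for the interior problem, in \cite{O}. Our choice of blow-up scale follows a familiar scheme; see for instance \cite{Se}.

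\section{Some properties of the limiting equation}

In this section $n\ge1$. We write $x=(x_1,x')$, $\nabla=(\partial_t,D)$ and $A[Y]=AY\cdot Y$, and $\Delta$ is the Laplacian in $x$. With $H=v_t+\frac12|Dv|^2$,
\[
\cL v=\nabla^2v[(1,Dv)]=(\partial_t+Dv\cdot D)H.
\]
Solutions are continuous viscosity solutions, and subsolutions satisfy $\cL v\ge0$. The equation is invariant under translations, rotations in $x$, addition of $c+ht$, and
\begin{equation}\label{sym}
v\mapsto Tr^{-2}v(Tt,rx),\qquad v\mapsto v(t,x+tb)-b\cdot x,\qquad v\mapsto-v(-t,x).
\end{equation}
We call these maps scaling, shear and reversal.

A function $u$ is $\infty$-harmonic if and only if $v(t,x)=u(x)$ solves \eqref{L}. Indeed, let $\phi$ touch $v$ at $z_0$, so that $\phi_t=0$ there. If $D\phi=0$, then $\cL\phi=\phi_{tt}$ has the right sign. Otherwise test $u$ with $\phi(t_0+b\cdot(x-x_0),x)$, where $b\cdot D\phi(z_0)=1$. The converse is clear.

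Since $\cL(v+\eta t^2)=\cL v+2\eta$, the theorem of sums \cite[Theorem 3.2]{CIL} gives the comparison principle for semicontinuous sub- and supersolutions on bounded open sets. The role of cones is played by the solution $\Gamma(t,x)=|x|^2/(2t)$, $t>0$.

\begin{lem}\label{cone}
Let $v$ be a continuous subsolution with $v\le v(0)+M$ on $[0,\tau]\times\overline B_r$, where $r^2\ge2M\tau$. Then $v\le v(0)+Mt/\tau+\Gamma$ in $(0,\tau]\times B_r$.
\end{lem}

\begin{proof}
Compare with $v(0)+\delta+Mt/\tau+\Gamma(t+\eps,x)$. Let $\eps\to0$ and then $\delta\to0$.
\end{proof}

\begin{lem}\label{equi}
A locally uniformly bounded sequence of continuous subsolutions $v_j$ is locally equicontinuous.
\end{lem}

\begin{proof}
Otherwise, after a translation and along a subsequence, there are $z_j,z_j'\to0$ with $\lim v_j(z_j)>\lim v_j(z_j')=:m$. The upper relaxed limit $w$ of $v_j-m$ is a subsolution with $w(0)>0$. Lemma \ref{cone} at $z'_j$ gives $w\le Ct+\Gamma$ near $0$ for $t>0$. Also $w\le M:=\frac32w(0)$ near $0$. For small $\tau$ and $r^2=2M\tau$, put
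\[
\phi=M\Bigl[\Bigl(\frac{|x|}r\Bigr)^{4/3}+\frac8{81}\Bigl(1-\frac{t^2}{\tau^2}\Bigr)+\frac12\Bigl(1-\frac t\tau\Bigr)\Bigr]+C\tau .
\]
Then $\cL\phi=0$ for $x\ne0$. A lower test function at $x=0$ has zero spatial gradient and negative second $t$-derivative. So $\phi$ is a supersolution. It dominates $w$ on the boundary of $(-\tau,\tau)\times B_r$; on the top use $\Gamma=M(|x|/r)^2$. Thus $w(0)\le\frac{97}{108}w(0)+C\tau$, which is false for small $\tau$.
\end{proof}

Fix a smooth $\psi$ with $\psi=0$ on $[0,2]$, $\psi''>0$ on $(2,\infty)$ and $\psi(3)>3$. For $\ell=x_1$ or $\ell=t$, let
\[
B_R^+=\{|z|<R,\ \ell>0\},\qquad O_\ell=\{\psi(|z|)<\ell(z)\}.
\]
The domain $O_\ell$ is smooth and convex, $B_2^+\subset O_\ell\subset B_3^+$, and $\partial O_\ell$ is positively curved outside its flat face.

\begin{lem}\label{approx}
Let $O$ be a ball or $O_\ell$. Let $\varphi$ be smooth and, in the second case, constant near the flat face. For $\eps>0$ there is $v^\eps\in C^\infty(\overline O)$ with
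\begin{equation}\label{Leps}
\cL v^\eps+\eps\Delta v^\eps=0\ \text{ in }O,\qquad v^\eps=\varphi\ \text{ on }\partial O.
\end{equation}
The gradients $\nabla v^\eps$ are bounded independently of $\eps$. As $\eps\to0$, $v^\eps$ converges uniformly to the solution of \eqref{L} with data $\varphi$.
\end{lem}

\begin{proof}
For $z,z_0\in\partial O$, the quantity $|\varphi(z)-\varphi(z_0)-\nabla\varphi(z_0)\cdot(z-z_0)|$ is at most a constant times the distance from $z$ to the tangent plane at $z_0$. Indeed, it vanishes if both points are near the flat face, and otherwise that distance is at least $c|z-z_0|^2$. So the bounded slope condition holds. Equation \eqref{Leps} is the elliptic Euler--Lagrange equation of $\int e^{H/\eps}$. Hence \cite[Section 11.3]{GT} and Schauder theory give a smooth solution whose gradient is bounded by the slope constant. Convergence follows from stability and comparison.
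\end{proof}

\section{A discussion of the exponent $\alpha_*$}

Let $f$ solve \eqref{herm} with $f(0)=0$ and $f'(0)=1$, and put
\[
f_1=-f''=kf-\xi f',\qquad f_2=f'+\xi f_1,\qquad f_3=\xi f_2+\tfrac12(1-\xi^2)f_1-f.
\]
Direct computation gives
\begin{equation}\label{ids}
\begin{gathered}
f_1'=(k-1)f_2-(k-2)\xi f_1,\qquad f_2'=\xi f_1',\qquad f_2(1)=kf(1),\\
f_3'=\tfrac12(1-\xi^2)f_1'+\xi f_2',\qquad kf_3=\tfrac{k-2}2(1-\xi^2)f_1+(k-1)\xi f_2.
\end{gathered}
\end{equation}

\begin{lem}\label{ode}
There is $\bar\xi>1$ such that, for $k$ near $k_*$, we have $f_1>0$ on $(0,\bar\xi]$, and each of $f_1'$, $f_2$ has exactly one zero in $[0,\bar\xi]$. These zeros $\xi_0<\xi_1$ are simple, $\frac12<\xi_1<\bar\xi$, and $\xi_1-1$ has the sign of $k_*-k$.
\end{lem}

\begin{proof}
First let $k=k_*$. The function $f_1$ solves \eqref{herm} with $k-2$ in place of $k$, and $f_1(0)=0<f_1'(0)$. By Sturm's theorem, $f_1>0$ on $(0,1]$. Hence $(e^{-\xi^2/2}f_1')'<0$ there. Since $f_2'=\xi f_1'$, $f_2(0)=1$ and $f_2(1)=0$, the function $f_1'$ has exactly one zero in $(0,1)$, and it is simple. Also $f_2>0$ on $[0,1)$ and $f_2'(1)<0$. These properties persist on a slightly larger interval and for nearby $k$. Finally, $f_2(1)=kf(1)$ has the sign of $k_*-k$, again by Sturm's theorem.
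\end{proof}

\begin{lem}\label{V}
For each $\beta<\alpha_*$ close to $\alpha_*$ there is a $C^1$ solution $V$ of \eqref{L} in the half-plane $\{x>0\}\subset\R^{1+1}$, continuous up to the boundary, with
\[
|V(z)|\le C\|z\|_\beta^{1+\beta},\qquad V_t(z)\ge c\|z\|_\beta^{2\beta},\qquad c>0 .
\]
\end{lem}

\begin{proof}
Let $k=1+1/\beta>k_*$. For $\rho>0$ and $|\xi|\le\xi_1$, set
\[
t=\rho^{k-2}f_1(\xi),\qquad x=\rho^{k-1}f_2(\xi),\qquad V=\rho^kf_3(\xi).
\]
By \eqref{ids}, on $(0,\xi_1)$ we have
\[
\bigl(\log(f_1^{k-1}/f_2^{k-2})\bigr)'=(f_1')^2/(f_1f_2).
\]
As $f_1$ is odd and $f_2$ is even, $(\xi,\rho)\mapsto(t,x)$ is a homeomorphism onto $\{x\ge0\}\setminus\{0\}$, and $\rho$ is comparable to $\|z\|_\beta^\beta$. Its Jacobian $\rho^{2k-4}(f_1')^2$ vanishes only on the curves $\xi=\pm\xi_0$. By \eqref{ids},
\[
dV=q\,dt+p\,dx,\qquad q=\tfrac12\rho^2(1-\xi^2),\quad p=\rho\xi .
\]
So $V$ is $C^1$ and $H=\rho^2/2$. The two bounds follow because $\xi_1<1$.

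Away from $\xi=\pm\xi_0$, the level curves of $H$ satisfy $dx/dt=p$. Hence $\cL V=0$ there. The curve $\xi=\xi_0$ also satisfies $dx/dt=p$, by the first identity in \eqref{ids}. If $\phi$ touches $V$ from above on this curve, differentiating twice along it gives $\cL\phi\ge dH/dt>0$.

No $C^2$ function touches $V$ from below there. Indeed, on the line $t=\text{const}$, $x$ is a strictly decreasing function of $\xi$, and at $\xi_0$ we have $dx/d\xi=0$ and $dp/d\xi=\rho$. So the difference quotients of $V_x$ tend to $-\infty$. The curve $\xi=-\xi_0$ is handled by reversal.
\end{proof}

For $k=k_*$, the same formulas give a nonlinear solution that vanishes on $\{x=0\}$. It is the model for the singularity in Theorem \ref{T3}.

\section{Proof of Theorem \ref{T4}}

We call $(q,p)\in\R\times\R^n$ a \emph{test gradient} of $v$ at $z$ if it lies in the superdifferential or the subdifferential of $v$ at $z$. We use two standard facts. Test gradients of a uniform limit of smooth functions are limits of their gradients at nearby points. An upper bound for $(q,p)\cdot Y$, valid for all test gradients, can be integrated along segments with direction $Y$. Put
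\[
H=q+\tfrac12|p|^2,\qquad N_1=-q,\qquad N_2=q+\tfrac12|p'|^2,\qquad N_3=\tfrac12|p|^2.
\]
We need two lemmas, which are proved in Sections \ref{s41} and \ref{s42}.

\begin{lem}\label{bern}
Let either $\ell=x_1$ and $N\in\{N_1,N_2\}$, or $\ell=t$ and $N=N_3$. Let $v\in C(\overline{B_3^+})$ solve \eqref{L}, be constant on $\{\ell=0\}$, and satisfy $0\le v\le M$. Then all test gradients at $z\in B_1^+$ satisfy
\[
N_+^7H_+\le C(n,M)\,v(z)^2.
\]
In particular, since $N_2\le H$, we have $N_2\le Cv(z)^{1/4}$ when $\ell=x_1$.
\end{lem}

For pairs $z,\tilde z\in\{x_1\ge0\}$ with $T:=t-\tilde t>0$, define
\[
F(z,\tilde z)=v(z)-v(\tilde z)-\frac{|x'-\tilde x'|^2}{2T}.
\]

\begin{lem}\label{nopath}
Let $0<\alpha<\alpha_*$. Let $v\in C(\{x_1\ge0\})$ solve \eqref{L} and vanish on $\{x_1=0\}$. Suppose that
\begin{gather}
|v(z)|\le C+C(1+\|z\|_\alpha)^\alpha x_1,\label{a}\\
F(z,\tilde z)\le CT(1+x_1)^{2\alpha}\quad\text{whenever }x_1=\tilde x_1.\label{b}
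\end{gather}
Then no path of pairs in $\{F>0\}$ joins $\{\tilde x_1=0\}$ to $\{x_1=0\}$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{T4}]
By a rotation, a shear or a reversal, we may assume that $\ell=t$ or $\ell=x_1$. These maps preserve the form of \eqref{growth}. For $R\ge1$ write
\[
v_R(t,x)=R^{-1-\alpha}v(R^{1-\alpha}t,Rx).
\]
This scaling multiplies $H$ and each $N_i$ by $R^{-2\alpha}$. Recall that $\alpha<1/8$.

\medskip
{\bf Step 1.} \emph{The case $\ell=t$.} For $|x_0|\le3R$, use \eqref{growth} with centers $0$ and $(0,x_0)$ at the point $(R^{1-\alpha},x_0)$. This gives $|s(0,x_0)|\le CR^{2\alpha}$. Then \eqref{growth} with center $(0,x)$ gives
\[
|v(t,x)|\le C_1+C_1R^{2\alpha}t\qquad\text{for }t\le3R^{1-\alpha},\ |x|\le3R .
\]
Apply Lemma \ref{bern} to $v_R+C_1R^{-1-\alpha}+C_1t$. For a fixed test gradient of $v$ we obtain
\[
R^{-14\alpha}|p|^{14}(C_1+R^{-2\alpha}H)_+\le CR^{2\alpha-2}.
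\]
Letting $R\to\infty$ gives $p=0$. So $v$ depends only on $t$, and is linear.

\medskip
{\bf Step 2.} \emph{From now on $\ell=x_1$. We verify \eqref{a} and \eqref{b}.} Fix a boundary point $z_0$, and put
\[
Q_R=\{|t-t_0|\le3R^{1-\alpha},\ |x-x_0|\le3R,\ x_1\ge0\},\qquad\Lambda=|s(z_0)|R^{-\alpha}.
\]
For a boundary point $\hat z\in Q_R$, use \eqref{growth} with centers $z_0$ and $\hat z$ at $\hat z+(1+\Lambda)Re_1$. This gives $|s(\hat z)-s(z_0)|\le C(1+\Lambda)^\alpha R^\alpha$. Using \eqref{growth} on the normal line through $\hat z$, we get
\begin{equation}\label{c}
|v-s(z_0)x_1|\le C_1+C_1(1+\Lambda)^\alpha R^\alpha x_1\quad\text{in }Q_R,
\end{equation}
with $C_1$ independent of $z_0$ and $R$. Taking $z_0=0$ proves \eqref{a}.

Fix $\Lambda_0$ with $C_1(1+\Lambda_0)^\alpha\le\Lambda_0$. Given $z=z_0+x_1e_1$, let
\[
R=\max\{2(1+x_1),\ (|s(z_0)|/\Lambda_0)^{1/\alpha}\}.
\]
Translate $z_0$ to $0$. By \eqref{c}, $|v_R|\le C$ in $B_3^+$. If $R=2(1+x_1)$, Lemma \ref{bern} for $v_R+C$ shows that test gradients of $v$ at $z$ satisfy $N_2\le C(1+x_1)^{2\alpha}$. Otherwise, after a reversal if necessary, $s(z_0)=\Lambda_0R^\alpha$. Then $v+C_1\ge0$ in $Q_R$ by \eqref{c}. Lemma \ref{bern} for $v_R+C_1R^{-1-\alpha}$ gives
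\[
N_2\le CR^{2\alpha}\Bigl(\frac{1+x_1}R\Bigr)^{1/4}\le C(1+x_1)^{2\alpha}.
\]
Since $q+b\cdot p'\le N_2+\frac12|b|^2$ for all $b\in\R^{n-1}$, integration along segments yields \eqref{b}.

\medskip
{\bf Step 3.} \emph{$v$ does not change sign.} Suppose that $v(z^+)>0>v(z^-)$. Choose a large $\tau>\max|t^\pm|$ and a small $h>0$ such that
\[
\phi(t,x)=h(1+t+\tau)+\Gamma(t+\tau,x)
\]
satisfies $\phi(z^+)<v(z^+)$ and $\phi(-t^-,x^-)<-v(z^-)$.

The closure of $\{t>-\tau,\ v>\phi\}$ avoids $\{x_1=0\}$ and $\{t=-\tau\}$. By \eqref{a}, its points with $t\le L$ satisfy $|x|\le CL^{1/(1-\alpha)}$ for large $L$. By comparison, the component of this set containing $z^+$ is unbounded, so it reaches every large time $L$. Adding the segment from $0$ to $z^+$, we get a path $\gamma^+$ in $\{-\tau<t\le L\}$ from $0$ to a point $z_L$ at time $L$. Along it $v\ge\phi-C$, with $C$ independent of $L$. In the same way we get a path $\gamma^-$ in $\{-L\le t<\tau\}$ from $0$ to a point $\tilde z_L$ at time $-L$, along which $-v(t,x)\ge\phi(-t,x)-C$.

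Let $z\in\gamma^+$ and $\tilde z\in\gamma^-$, with $z=z_L$ or $\tilde z=\tilde z_L$. Then $T\ge L-\tau$, and
\[
F(z,\tilde z)\ge hT+\frac{|x-\tilde x|^2}{2(T+2\tau)}-\frac{|x-\tilde x|^2}{2T}-C\ge hL-CL^{2\alpha/(1-\alpha)}>0
\]
for large $L$. The path $(z_L,0)\to(z_L,\tilde z_L)\to(0,\tilde z_L)$ contradicts Lemma \ref{nopath}. After a reversal we may therefore assume $v\ge0$.

\medskip
{\bf Step 4.} \emph{$v$ is linear.} Lemma \ref{bern} for $v_R$ gives $(N_i)_+^7H_+\le CR^{14\alpha-2}v^2$ for $i=1,2$. Let $R\to\infty$. It follows that
\begin{equation}\label{d}
\text{every test gradient with $H>0$ has $q=0$ and $p'=0$.}
\end{equation}
For a boundary point $z_0$ and $T>0$, let
\[
\sigma(T)=\max_x\,\bigl[v(t_0+T,x)-\Gamma(T,x-x_0)\bigr]\ge0 .
\]
Then $\sigma(0+)=0$. Comparison with the functions $c+ht+\Gamma(z-z_0)$ shows that $\sigma$ is convex.

Suppose that $h=\sigma'(T)$ exists and is positive. Then $\sigma(T)>0$, so a maximum point $\bar z$ has $\bar x_1>0$. The superdifferential of $v$ at $\bar z$ contains a vector with $p=(\bar x-x_0)/T$ and $H=h$. By \eqref{d},
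\begin{equation}\label{e}
\bar x=x_0+T\sqrt{2h}\,e_1,\qquad v(\bar z)=\sigma(T)+hT .
\end{equation}
Put $h'=v(\bar z)^2/(2\bar x_1^2)$. The solution $v(\bar z)-h'(\bar t-t)-\Gamma(\bar z-z)$, defined for $t<\bar t$, is nonpositive on $\{x_1=0\}$ and outside a bounded set. It is also at most $v(\bar z)$. Since $v\ge0$, comparison shows that it lies below $v$. Evaluating on the ray from $\bar z$ in the direction $-(1,p)$ gives $h\le h'$. By \eqref{e}, this means $T\sigma'(T)\le\sigma(T)$.

With convexity we conclude that $\sigma(T)=h(z_0)T$ for some $h(z_0)\ge0$. If $h=h(z_0)>0$, then \eqref{e} shows that $v=\sqrt{2h}\,x_1$ on the ray $z_0+T(1,\sqrt{2h}\,e_1)$, $T>0$. For any other boundary point $\hat z$ we have $v\le h(\hat z)(t-\hat t)+\Gamma(z-\hat z)$ when $t>\hat t$. Going to infinity along the ray gives $h(z_0)\le h(\hat z)$. So $h$ is constant.

If $h>0$, the rays fill the half-space and $v=\sqrt{2h}\,x_1$. If $h=0$, then $0\le v\le\Gamma(z-z_0)\to0$ as $t_0\to-\infty$.
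\end{proof}

\subsection{Proof of Lemma \ref{bern}}\label{s41}
Fix $0<\delta<1/3$. Choose $\varphi$ as in Lemma \ref{approx} with $v+\delta\le\varphi\le v+3\delta$ on $\partial O_\ell$, and let $w=v^\eps$ and $(q,p)=\nabla w$. Then $\delta\le w\le M+1$, and $|w-v|\le4\delta$ for small $\eps$. Let $0\le\zeta\le1$ be a cut-off function supported in $\{|z|<2\}$ and equal to $1$ on $\{|z|\le1\}$. It suffices to bound
\[
\Phi=\zeta^{16}N_+^7H_+w^{-2}
\]
by $C(n,M)$ when $\eps$ is small in terms of $\delta$.

On $\{\ell=0\}$ we have $N=0$. So we may assume that $\Phi$ has an interior maximum that is at least $1$, and we compute at that point. There $N>0$ and $H\ge c_\delta>0$, because $\nabla w$ is bounded independently of $\eps$. Put
\[
X=\partial_t+p\cdot D,\qquad a=DH=Xp,\qquad Z=Xw=H+\tfrac12|p|^2,\qquad Y=Z/w.
\]
Note that $H$, $N$ and $\frac12|p|^2$ are all at most $Z$. Define
\[
\mathcal A\phi=\nabla^2\phi[(1,p)]+2a\cdot D\phi+\eps\Delta\phi,\qquad\langle\phi\rangle^2=(X\phi)^2+\eps|D\phi|^2.
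\]
Then $\mathcal A\log\phi=\mathcal A\phi/\phi-\langle\log\phi\rangle^2$. Differentiating \eqref{Leps} gives $\mathcal Aq=\mathcal Ap_i=0$. Hence
\begin{gather*}
\mathcal Aw=2a\cdot p,\qquad\mathcal AH=|a|^2+\eps|D^2w|^2,\\
\mathcal AN_1=0,\qquad\mathcal AN_2\ge|a'|^2,\qquad\mathcal AN_3\ge0 .
\end{gather*}
As $XH=-\eps\Delta w$, we also have $\langle H\rangle^2\le n\eps\mathcal AH$.

Let $E=\langle\log H\rangle+16\langle\log\zeta\rangle+2\sqrt\eps|p|/w$. From $\nabla\log\Phi=0$ we get
\[
7\langle\log N\rangle\le2Y+E,\qquad|7X\log N-2Y|\le E.
\]
Moreover $|XH|/w\le YE$. Therefore
\begin{equation}\label{f}
0\ge\mathcal A\log\Phi\ge\frac{10}7Y^2-CE(Y+E)+I+\frac{\mathcal AH}H+16\mathcal A\log\zeta,
\end{equation}
where $I=7\mathcal AN/N-4a\cdot p/w$.

For $N_1$ we have $a\cdot p=XN+XH$, and for $N_3$ we have $a\cdot p=XN$. In both cases $I\ge-\frac87Y^2-CYE$. For $N_2$ we have $a_1p_1=XH-XN$, so
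\[
I\ge\frac{7|a'|^2}N-\frac{4a'\cdot p'}w+\frac{8NZ}{7w^2}-CYE\ge\frac{4N(2Z-|p'|^2)}{7w^2}-CYE\ge-CYE .
\]
Finally, for small $\eps$,
\[
E^2\le C_\delta\,\eps\,\frac{\mathcal AH}H+C\frac{1+Z}{\zeta^2},\qquad16\mathcal A\log\zeta\ge-\frac{|a|^2}{2H}-C\frac{1+Z}{\zeta^2}.
\]
Now \eqref{f} and Young's inequality give $Y^2\le C(1+Z)/\zeta^2$. This implies $\zeta^2Z\le Cw$, and thus $\Phi\le(\zeta^2Z)^8w^{-2}\le C(n,M)$. \qed

\subsection{Proof of Lemma \ref{nopath}}\label{s42}
We begin with a finite-dimensional fact.

\begin{lem}\label{pass}
Let $\cD$ be a compact convex polytope with nonempty interior, let $G$ be $C^2$ near $\cD$, and let $c_0\in\R$. Assume the following at every point of $\cD\cap\{G>c_0\}$.
\begin{enumerate}
\item[(i)] If $\nabla G=0$, then $\nabla^2G$ is positive definite on some two-dimensional plane.
\item[(ii)] If the point lies on a facet and $\nabla G$ is orthogonal to that facet, then $\nabla^2G[Y]>0$ for some $Y$ parallel to it.
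\end{enumerate}
Let $\partial\cD\cap\{G>c_0\}$ be the union of disjoint relatively open sets $\Sigma^\pm$. Then no path in $\cD\cap\{G>c_0\}$ joins $\Sigma^+$ to $\Sigma^-$.
\end{lem}

\begin{proof}
Suppose that such a path exists. By Hausdorff compactness there is a largest $c>c_0$ for which a compact connected subset of $\cD\cap\{G\ge c\}$ meets both $\Sigma^+$ and $\Sigma^-$. Let $U=\cD\cap\{G>c\}$. By (i), $G$ has no interior local maximum above $c_0$. So each component of $U$ meets $\partial\cD$, and each interior point with $G=c$ lies in $\overline U$. By the maximality of $c$, each component of $U$ meets exactly one of $\Sigma^\pm$. Give it the corresponding sign.

We claim that each $w\in\cD\cap\{G\ge c\}$ has a neighborhood in which all points of $U$ have the same sign, and that this sign is $\pm$ if $w\in\Sigma^\pm$. The claim produces a locally constant sign on $\cD\cap\{G\ge c\}$ that equals $\pm$ on $\Sigma^\pm$. This contradicts the choice of $c$.

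The claim is clear if $G(w)>c$, or if $w$ is an interior point with $\nabla G(w)\ne0$. Let $w$ be an interior critical point with $G(w)=c$. Let $\Pi$ be the plane in (i), and let $Y\in\Pi$ be a unit vector. For small $r$, the circle of radius $r$ about $w$ in $w+\Pi$ has a connected neighborhood $W\subset U$. If $w'\in U$ is close to $w$, then by convexity $G$ is nondecreasing along one of the segments $w'\pm[0,r]Y$. This segment ends in $W$, which proves the claim at $w$.

Finally, let $w$ lie on a facet, with $G(w)=c$. By (ii) there is a unit vector $Y$ parallel to the facet such that $\partial_YG>0$ or $\partial_Y^2G>0$ near $w$. So, for small $r$, there is $\gamma>0$ with the following property. From each $w'\in U$ close to $w$, $G$ increases monotonically, and by at least $\gamma$, along one of the segments $w'\pm[0,r]Y$. Follow this segment, stopping if it meets $\partial\cD$. If it does not, move from its endpoint perpendicularly toward the hyperplane of the facet. We reach $\partial\cD$ after a distance at most $|w'-w|$, and so without leaving $U$. In both cases $w'$ is joined in $U$ to a boundary point near $w$.
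\end{proof}

\begin{proof}[Proof of Lemma \ref{nopath}]
Suppose that there is such a path, and that $F\ge4c_0>0$ on it.

\medskip
{\bf Step 1.} Take $V$ from Lemma \ref{V} with $\alpha<\beta<\alpha_*$. The solutions $\lambda^2V(t,x/\lambda)$ tend to zero locally uniformly as $\lambda\to0$. Replacing $V$ by one of them, we may assume that
\[
G_0(z,\tilde z):=F(z,\tilde z)-V(t,x_1)+V(\tilde t,\tilde x_1)\ge3c_0
\]
on the path. Consider the polytope
\begin{multline*}
\cD=\{\delta\le x_1,\tilde x_1\le L,\quad t\le L^{1-\beta},\quad\tilde t\ge-L^{1-\beta},\quad T\ge\tau,\\
|x_i|,|\tilde x_i|\le R\ \text{ for }i\ge2\}
\end{multline*}
and the function
\[
G=G_0^\eps+\eta(t^2+\tilde t^2)-\kappa(|x'|^2+|\tilde x'|^2).
\]
Here $G_0^\eps$ is $G_0$ with $v$ and $V$ replaced by smooth solutions $v^\eps$ and $V^\eps$ of the equation in \eqref{Leps}. They are obtained from Lemma \ref{approx} on a large ball in the open half-space and a large disc in the open half-plane. We can thus make both $\eps$ and $\sup_\cD|G_0^\eps-G_0|$ as small as we like. The constants are chosen in the order $L,\eta,\tau,\kappa,R,\delta$, and the approximation is chosen last.

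On $\cD\cap\{G>0\}$, \eqref{a} gives
\[
\kappa(|x'|^2+|\tilde x'|^2)+\frac{|x'-\tilde x'|^2}{2T}\le C(1+|x'|+|\tilde x'|)^{1/2}.
\]
With $b=(x'-\tilde x')/T$, it follows that
\begin{equation}\label{g}
|x'|+|\tilde x'|\le C\kappa^{-2/3},\qquad|b|^2\le C\kappa^{-1/3},
\end{equation}
where $C$ does not depend on $\kappa$ or on the later choices. In particular, for large $R$ we have $G\le0$ on the facets $|x_i|=R$ and $|\tilde x_i|=R$.

\medskip
{\bf Step 2.} We show that $G\le c_0$ on $\partial\cD\cap\{x_1=\tilde x_1\}$. When $x_1=\tilde x_1$, \eqref{b} gives
\[
G_0\le CT(1+L)^{2\alpha}-\int_{\tilde t}^tV_t(\theta,x_1)\,d\theta .
\]
If $x_1=L$, $t=L^{1-\beta}$ or $\tilde t=-L^{1-\beta}$, the integral is at least $cTL^{2\beta}$. So $G_0\le0$ there once $L$ is large. If $T=\tau$, then $G_0\le c_0/2$ for small $\tau$. If $x_1=\delta$, then $G_0\le v(z)-v(\tilde z)\le c_0/2$ for small $\delta$. This last bound uses $V_t\ge0$ up to $\{x_1=0\}$, which is where $\beta<\alpha_*$ enters. The assertion follows if $\eta$ and the approximation error are small.

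Thus $\partial\cD\cap\{G>c_0\}$ splits into relatively open sets $\Sigma^\pm$ according to the sign of $x_1-\tilde x_1$. On the given path, replace $x_1$ and $\tilde x_1$ by their maxima with $\delta$. For our choice of constants, the new path lies in $\cD\cap\{G>c_0\}$. It joins $\Sigma^+$ to $\Sigma^-$, because $x_1$ and $\tilde x_1$ do not both vanish where $F>0$.

\medskip
{\bf Step 3.} It remains to check the hypotheses of Lemma \ref{pass}. Suppose that $G>0$ and $D_xG=0$ at a point of $\cD$. Then $p=Dv^\eps(z)$ satisfies $p_1=V^\eps_x(t,x_1)$ and $p'=b+2\kappa x'$. By the equations for $v^\eps$ and $V^\eps$, the average of $\nabla^2(v^\eps-V^\eps)(z)[Y]$ over the $2n$ vectors
\[
Y=(1,\,p\pm\sqrt{n\eps}\,e_i)
\]
is zero. Choose one of them for which this quantity is nonnegative.

Similarly, if $D_{\tilde x}G=0$, then $\tilde p=Dv^\eps(\tilde z)$ satisfies $\tilde p_1=V_x^\eps(\tilde t,\tilde x_1)$ and $\tilde p'=b-2\kappa\tilde x'$. Choose $\tilde Y=(1,\tilde p\pm\sqrt{n\eps}\,e_i)$ with $\nabla^2(v^\eps-V^\eps)(\tilde z)[\tilde Y]\le0$.

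The Hessian of $|x'-\tilde x'|^2/(2T)$ is the quadratic form
\[
T^{-1}\bigl|(dx'-b\,dt)-(d\tilde x'-b\,d\tilde t)\bigr|^2.
\]
Hence \eqref{g} yields
\[
\nabla^2G[(\mu Y,\tilde\mu\tilde Y)]\ge\bigl(2\eta-C\kappa^{2/3}-C\eps\bigr)(\mu^2+\tilde\mu^2)\ge\eta(\mu^2+\tilde\mu^2).
\]
If only one of $D_xG$, $D_{\tilde x}G$ vanishes, the same bound holds with the other coefficient equal to zero.

This proves (i). For (ii), use $(0,\tilde Y)$ on the facets that constrain only $z$, use $(Y,0)$ on those that constrain only $\tilde z$, and use $(Y,\tilde Y)$ on $\{T=\tau\}$. Lemma \ref{pass} now contradicts Step 2.
\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T2}}

We may assume $\|g\|_{C^{1,1}}\le1$. Then $u$ is $1$-Lipschitz on $\overline\Omega$, by comparison with cones \cite{CEG}. We prove a stronger form of \eqref{main}: for each $x_0\in\partial\Omega$ there is a vector $P$ such that
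\begin{equation}\label{intr}
|u(x)-u(x_0)-P\cdot(x-x_0)|\le C\|(t,x-x_0-tP)\|_\alpha^{1+\alpha}\quad\forall\,x\in\overline\Omega,\ t\in\R.
\end{equation}
The choice $t=0$ shows that $P=Du(x_0)$ and gives \eqref{main}.

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\nu$ be the inner unit normal. Call $P\in Dg(x_0)+\R\nu(x_0)$ a \emph{$(K,\rho)$-slope} at $x_0$ if
\[
|u(x)-u(x_0)-P\cdot(x-x_0)|\le K\bigl(\rho+\|(Kt,x-x_0-tP)\|_\alpha\bigr)^{1+\alpha}
\]
for all $x\in\overline\Omega$ and $t\in\R$. Let $K(\rho)$ be the infimum of those $K$ for which such a slope exists for all $g$ and $x_0$. The choice $P=Dg(x_0)$ shows that $K(\rho)\le4\rho^{-\alpha}$. Testing at $x=x_0+\rho\nu$ and $t=0$ shows that $|P|\le C(1+K\rho^\alpha)$ for small $\rho$. So \eqref{intr} follows if $K(\rho)$ stays bounded as $\rho\to0$.

Suppose instead that $K_j:=2K(\rho_j)\to\infty$. There are solutions $u_j$ and points $x_j\in\partial\Omega$ at which no $(K_j/4,\rho_j)$-slope exists, whereas $u_j$ has a $(K_j,\rho_j)$-slope at every boundary point.

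\medskip
{\bf Step 1.} Let $P_j$ be $(CK_j,\rho_j)$-slopes at $x_j$, and let $r_j\ge\rho_j$ satisfy $K_jr_j^\alpha\le C$. Then $P_j$ is bounded and $r_j\to0$. Put $T_j=r_j^{1-\alpha}/K_j$ and
\[
X_j(t,y)=x_j+T_jtP_j+r_jy,\qquad
v_j=\frac{u_j(X_j)-u_j(x_j)-P_j\cdot(X_j-x_j)}{K_jr_j^{1+\alpha}} .
\]
By \eqref{sym}, $v_j$ solves \eqref{L} in $\Omega_j=X_j^{-1}(\Omega)$. Moreover,
\begin{equation}\label{h}
|v_j(z)|\le C(\rho_j/r_j+\|z\|_\alpha)^{1+\alpha}.
\end{equation}
Write $\nu(x_j)\cdot(X_j-x_j)=r_jm_j\ell_j$, where $\ell_j$ is linear, $|\nabla\ell_j|=1$ and $m_j\ge1$. Along a subsequence, $\ell_j\to\ell$. We claim that a further subsequence of $v_j$ converges to a multiple of $\ell$, locally uniformly up to the boundary.

On bounded sets, $|X_j-x_j|^2\le Cr_j^{2-2\alpha}=o(r_j^{1+\alpha})$. Since the domain and the data are $C^{1,1}$, it follows that $\Omega_j$ converges locally to $\{\ell>0\}$, and that $v_j\to0$ locally uniformly on $\partial\Omega_j$. On a fixed ball choose $\eps_j\to0$ with $|v_j|<\eps_j$ on $\partial\Omega_j$. Apply Lemma \ref{equi} to $(v_j-\eps_j)_+$, extended by zero, and do the same for the reversal of $v_j$. We obtain a limit $v$ that solves \eqref{L} and vanishes continuously on $\{\ell=0\}$.

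To check \eqref{growth} at $z_0$, take $\hat z_j\in\partial\Omega_j$ with $\hat z_j\to z_0$. Let $\hat P_j$ be a $(K_j,\rho_j)$-slope at $X_j(\hat z_j)$. The affine function
\[
A_j=\frac{(\hat P_j-P_j)\cdot(X_j-X_j(\hat z_j))}{K_jr_j^{1+\alpha}}
\]
satisfies
\[
|v_j-v_j(\hat z_j)-A_j|\le\bigl(1+\|(t-\hat t_j,\,y-\hat y_j-(t-\hat t_j)DA_j)\|_\alpha\bigr)^{1+\alpha}.
\]
The slice $\Omega_j\cap\{t=\hat t_j\}$ contains a unit ball touching $\hat y_j$, so $DA_j$ is bounded. The inequality then shows that $A_j$ is locally bounded. Like $v_j$, and for the same reason, $A_j\to0$ on $\partial\Omega_j$. Its limit is therefore a multiple of $\ell$, and \eqref{growth} holds. Theorem \ref{T4} proves the claim.

\medskip
{\bf Step 2.} Apply Step 1 to $(K_j,\rho_j)$-slopes $P_j$ with $r_j=\rho_j$, and let $s\ell$ be the limit. Put
\[
b_j=s\,\nu(x_j)/m_j,\qquad P_j'=P_j+K_j\rho_j^\alpha b_j.
\]
The rescaled function that belongs to $P_j'$ at scale $\rho_j$ is $(v_j-s\ell_j)(t,y+tb_j)$. It tends to zero locally uniformly, and it is bounded by $C(1+\|z\|_\alpha)^{1+\alpha}$. In particular, $P_j'$ is a $(CK_j,\rho_j)$-slope.

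\medskip
{\bf Step 3.} Since $P_j'$ is not a $(K_j/4,\rho_j)$-slope, there are $\bar x_j$ and $\bar t_j$ with
\[
|u_j(\bar x_j)-u_j(x_j)-P_j'\cdot(\bar x_j-x_j)|>\tfrac14K_jr_j^{1+\alpha},
\]
where now $r_j=\rho_j+\|(K_j\bar t_j/4,\ \bar x_j-x_j-\bar t_jP_j')\|_\alpha$. The left side is at most $C(r_j+r_j^{1-\alpha}/K_j)$. Hence $K_jr_j^\alpha\le C$, and Step 1 applies to $P_j'$ and $r_j$.

The rescaled functions have absolute value at least $1/4$ at a bounded sequence of points. So their limit is a nonzero linear function. If $\rho_j/r_j\to0$, this contradicts \eqref{h}. Otherwise $r_j/\rho_j$ is bounded along a subsequence, and the limit is zero by Step 2. This contradiction proves \eqref{intr}.
\end{proof}

For Theorem \ref{T2} we use two results of Xu. First, planar $\infty$-harmonic functions are in $C^{1,1/3}_{\rm loc}$ \cite[Theorem 1.1]{X}. Second, a nonaffine entire planar solution of polynomial growth has a nonzero blow-down of degree $d^2/(2d-1)$ for an integer $d\ge2$ \cite[Theorem 1.3]{X}. Thus entire solutions of growth $o(|x|^{4/3})$ are affine. We need an interior estimate that is invariant under \eqref{sym}.

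\begin{lem}\label{inner}
Let $0<\alpha<\alpha_*$ and $Q=[-1,1]\times\overline B_1\subset\R^{1+2}$. Let $v$ be defined near $Q$ and obtained from a planar $\infty$-harmonic function by the invariances of \eqref{L}. If $|v|\le M$, then $\|v(0,\cdot)\|_{C^{1,\alpha}(B_{1/4})}\le C(\alpha,M)$.
\end{lem}

\begin{proof}
{\bf Step 1.} For $z_0\in Q$, let $K(z_0)$ be the least $K$ such that
\begin{multline}\label{i}
|v(z)-v(z_0)-\nabla v(z_0)\cdot(z-z_0)|\\
\le K\|(K(t-t_0),\,x-x_0-(t-t_0)Dv(z_0))\|_\alpha^{1+\alpha}
\end{multline}
on $Q$. The function $K$ is bounded, since $v\in C^{1,1/3}$ and $\frac{1+\alpha}{1-\alpha}<\frac43$. A scaling multiplies $K$ by $Tr^{\alpha-1}$, and the other invariances preserve it. Let $d$ be the distance to $\partial Q$ in the metric $|t|^{1/2}+|x|$. It suffices to bound $d^{1+\alpha}K$ in terms of $\alpha$ and $M$.

If this is impossible, take functions $v_j$ and points where $d^{1+\alpha}K$ tends to infinity and is at least half its supremum. Translate these points to $0$, and scale with $T=r^2$ so that $K(0)=1$. Then $|v_j|\le M$ and $K\le16$ on sets exhausting $\R^{1+2}$. By \eqref{i}, $\nabla v_j(0)$ is bounded.

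Choose a point at which \eqref{i} fails for $z_0=0$ and $K=1/2$. Its size $r_j=\|(t,x-tDv_j(0))\|_\alpha$ is bounded, because the left side of \eqref{i} is at most $C(1+r_j)$. Use a shear and subtract $c+ht$ to make $v_j(0)=0$ and $\nabla v_j(0)=0$. Then scale with $r=r_j$ and $T=r_j^{1-\alpha}$. By \eqref{i}, the resulting functions are locally uniformly Lipschitz. In the limit we get an entire solution $v\not\equiv0$ with $v(0)=0$, $\nabla v(0)=0$ and $K\le16$.

Each normalized $v_j$ is constant along some direction, and hence so is $v$. If this direction is $(1,-b)$, then $v(0,x)+b\cdot x$ is an entire planar $\infty$-harmonic function of growth $O(|x|^{1+\alpha})$. It is affine, so $v\equiv0$, a contradiction. In the remaining case $v$ is a solution in one space variable $x\in\R$.

\medskip
{\bf Step 2.} For $a,b>0$, let
\[
J=v(t,x)-v(t,x+a)-v(t,x+b)+v(t,x+a+b),\qquad\Psi=a^{3/4+\alpha}b^{1/4}.
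\]
By \eqref{i}, $v_x(t,\cdot)$ is uniformly $\alpha$-H\"older continuous. Therefore
\[
|J|/\Psi\le C\min(a/b,b/a)^{1/4-\alpha}.
\]
Suppose that $J\not\equiv0$. After a reversal, $m=\sup J/\Psi>0$. Normalizing along a maximizing sequence as in Step 1, so that $a+b=1$, we may assume that $m$ is attained. Let $\bar z_1,\dots,\bar z_4$ be the corresponding four points. Near them, maximize over $z_i=(t_i,y_i)$ the function
\begin{multline*}
v(z_1)-v(z_2)-v(z_3)+v(z_4)-m\Psi(y_2-y_1,y_3-y_1)\\
-j(y_1-y_2-y_3+y_4)^2-j\sum_i(t_i-t_1)^2-\sum_i|z_i-\bar z_i|^4 .
\end{multline*}
Since $v$ is locally Lipschitz, at the maximum we have $|z_i-\bar z_i|^4=O(1/j)$, and the spatial test gradients $p_i$ are bounded. They satisfy
\begin{gather*}
p_2-p_1=m\Psi_b+o(1),\qquad p_3-p_1=m\Psi_a+o(1),\\
p_1-p_2-p_3+p_4=O(j^{-3/4}).
\end{gather*}
Apply the theorem of sums to the vector with components $(1,p_i)$, and let $j\to\infty$. We obtain
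\[
0\le D^2\Psi[(\Psi_b,\Psi_a)]=-\frac{3/4+\alpha}{16}\,\frac{\Psi^3}{a^2b^2},
\]
which is absurd.

So $J\equiv0$, and $v=xB(t)+A(t)$ with $B(0)=0$. Use \eqref{i} with $z_0=(0,x)$ and $z=(t,x)$, and let $x\to\infty$. This gives $B(t)=B'(0)t$. The bound $|v|\le C\|z\|_\alpha^{1+\alpha}$ then forces $B=0$. Thus $v=A(t)$ is linear, so $v\equiv0$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For $x_0\in\partial\Omega$, let $d_{x_0}(x)=\inf_t\|(t,x-x_0-tDu(x_0))\|_\alpha$. This function is $1$-Lipschitz in $x$. For $x\in\overline\Omega$ and $r\le2\operatorname{diam}\Omega$, the set $\Omega\cap B(x,r)$ contains a ball of radius comparable to $r$. Comparing two expansions \eqref{intr} on such a ball gives
\begin{equation}\label{j}
|Du(x_0)-Du(y_0)|\le C\bigl(d_{x_0}(x)+d_{y_0}(x)\bigr)^\alpha\qquad\forall\,x_0,y_0\in\partial\Omega,\ x\in\overline\Omega.
\end{equation}

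For $x\in\Omega$, let $r=r(x)=\inf_{x_0}d_{x_0}(x)>0$. Choose $x_0$ with $d_{x_0}(x)\le2r$, and put $P=Du(x_0)$. We claim that, for a small fixed $c$, the set
\[
\{x+tP+\xi:\ |t|\le(cr)^{1-\alpha},\ |\xi|\le cr\}
\]
lies in $\Omega$. On this set $d_{x_0}\le Cr$. If it contained some $y_0\in\partial\Omega$, then \eqref{j} would give $|Du(y_0)-P|\le Cr^\alpha$. Hence $d_{y_0}(x)\le2cr+Cc^{1-\alpha}r<r$, which is impossible.

By \eqref{intr}, $|u(y)-u(x)-P\cdot(y-x)|\le Cr^{1+\alpha}$ on this set. After a shear and a scaling, Lemma \ref{inner} yields
\[
|Du(x)-P|\le Cr^\alpha,\qquad|Du(y)-Du(x)|\le C|x-y|^\alpha\ \text{ if }|x-y|<cr/4.
\]
If $|x-y|\ge cr(x)/4$, then $r(x)+r(y)\le C|x-y|$. The H\"older bound now follows from the first inequality, at $x$ and at $y$, together with \eqref{j}.
\end{proof}

\appendix
\section{Sharpness: proof of Theorem \ref{T3}}

We first transfer the construction of Lemma \ref{V} to the $\infty$-Laplacian.

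\begin{lem}\label{sub}
For each $\beta>\alpha_*$ close to $\alpha_*$ there is a continuous $\infty$-subharmonic function $w(t,x)$ on a square $[0,r_0]^2$ such that
\begin{enumerate}
\item[(i)] $w(t,0)\le t$, $w(0,x)=0$, and $w=t(1+o(1))$ as $(t,x)\to0$;
\item[(ii)] for each small $r$ there is $\sigma$, comparable to $r^{1-\beta}$, with $w(\sigma,r)-\sigma\ge cr^{1+\beta}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $k=1+1/\beta<k_*$. For $0<\rho\le\rho_0$ and $0\le\xi\le\bar\xi$, put $h=\rho^2/2$, $\theta=\rho\xi$ and $U(h,\theta)=\rho^kf(\xi)$. Then $U_h+U_{\theta\theta}=0$. Define
\[
z=t+ix=e^{-h+i\theta}(U_h+iU_\theta),\qquad w=U_h-U.
\]
We compute
\[
z_\theta=e^{-h+i\theta}w_\theta,\qquad z_h=e^{-h+i\theta}(w_h+iw_\theta).
\]
So $dw=P\cdot dz$ with $P=e^{h+i\theta}$, and the Jacobian of $(\theta,h)\mapsto z$ is $e^{-2h}w_\theta^2$. For small $\rho_0$, the function $w_\theta=\rho^{k-3}(f_1'-\rho^2f')$ vanishes on a single smooth curve near $\xi=\xi_0$, and $w_h>0$ on that curve. Moreover, with smooth error terms,
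\begin{gather*}
t=\rho^{k-2}f_1\cdot(1+O(\rho^2)),\qquad x=\rho^{k-1}(f_2+O(\rho^2)),\\
w-t=\rho^k(f_3+O(\xi\rho^2)).
\end{gather*}

For small $\tau>0$, the level set $\{t=\tau\}$ is a graph over an interval $[\xi_\tau,\bar\xi]$. It starts at $\rho=\rho_0$, and $\xi_\tau\to0$ as $\tau\to0$. By the sign of the Jacobian, $x$ is strictly monotone along it, going from about $\rho_0^{k-1}$ to a negative value. On $\{t=0\}=\{\xi=0\}$, $x$ is increasing in $\rho$. Hence $w$ is a well defined continuous function on a small square, with $w(0)=0$. It is $C^1$ inside, with $Dw=P$.

Where $w_\theta\ne0$, the level curves of $|Dw|$ are tangent to $Dw$, so $\Delta_\infty w=0$. The curve $\{w_\theta=0\}$ is also tangent to $Dw$, and $|Dw|$ increases along it in the direction of $Dw$. Differentiating twice along this curve shows that upper test functions satisfy $\Delta_\infty\phi>0$ there. So $w$ is a subsolution.

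Since $\xi_1>1$, the last identity in \eqref{ids} gives $f_3(\xi_1)<0<f_3(1/2)$. Now (i) follows from the expansions, and (ii) follows by taking $\xi=1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
With $\psi$ as in Section 2, let
\[
\Omega=\{x\in\R^n:\psi(|x|)<x_1\},\qquad g=x_2\bigl(1+\psi(2|x|)\bigr)\ \text{ near }\overline\Omega.
\]
By uniqueness, $u$ is odd in $x_2$. Put $\phi=u-x_2$. Fix $\gamma<\alpha_*<\beta$, both close to $\alpha_*$.

On the curved part of $\partial\Omega$ we have $\psi(2|x|)\ge\psi(4)>0$. So, by Lemma \ref{sub}(i), for large $\lambda$ we have $\lambda w(x_2/\lambda,x_1/\lambda)\le u$ on the boundary of $\Omega\cap\{x_2>0\}$. By comparison the same holds inside. Thus for each small $r$ there is $\sigma$, comparable to $r^{1-\beta}$, with
\begin{equation}\label{low}
\phi(re_1+\sigma e_2)\ge cr^{1+\beta}.
\end{equation}

Next, $Du(0)=e_2$, because $\phi$ vanishes on $\{x_1=0\}$ and on $\{x_2=0\}$ near $0$. Apply \eqref{intr} at $0$ with exponent $\gamma$. For small $R$, the solution $v(t,y)=\phi(Re_1+y+te_2)$ of \eqref{L} satisfies $|v|\le CR^{1+\gamma}$ on $[0,R^{1-\gamma}]\times\overline B_{R/2}$, and $v(0)=0$. Lemma \ref{cone} gives
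\begin{equation}\label{up}
\phi(Re_1+te_2)\le CR^{2\gamma}t\qquad\text{for }0<t\le cR^{1-\gamma}.
\end{equation}

Suppose that \eqref{main} holds near $0$ for some $\alpha>\alpha_*$, and take $\beta<\alpha$. At the boundary point $\sigma e_2$ we then have
\[
|\phi(ye_1+\sigma e_2)-sy|\le Cy^{1+\alpha}
\]
for some $s=s(\sigma)$ and all small $y>0$. The choice $y=r$ and \eqref{low} give $s\ge cr^\beta$. The choice $y=R:=c'r^{\beta/\alpha}$, with $c'$ small, then gives
\[
\phi(Re_1+\sigma e_2)\ge cR^{1+\alpha}.
\]
Here $\sigma$ is comparable to $R^{\alpha(1-\beta)/\beta}$. This exponent exceeds $1-\gamma$ when $\beta$ and $\gamma$ are close to $\alpha_*$, so \eqref{up} applies with $t=\sigma$. Letting $r\to0$, we find
\[
1+\alpha\ge2\gamma+\alpha(1-\beta)/\beta .
\]
As $\beta,\gamma\to\alpha_*$, this becomes $(1-2\alpha_*)(1-\alpha/\alpha_*)\ge0$. That contradicts $\alpha>\alpha_*$.
\end{proof}

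\end{document}
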